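# Asynchronous Minimum Spanning Trees with Near-Linear Message Complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

In a synchronous CONGEST network whose nodes know their neighbors' identifiers, a minimum spanning tree (MST) can be computed with $\tilde O(n)$ messages. In an asynchronous network, the best known bound has been $\tilde O(n^{3/2})$ since 2018, even for computing an arbitrary spanning tree. We close this gap with an asynchronous algorithm that elects a leader and computes the MST using $\tilde O(n)$ messages. It uses only private randomness and tolerates an adaptive scheduler. We also compute the MST asynchronously in near-optimal time $\tilde O(D+\sqrt n)$ with $\tilde O(n^{3/2})$ messages, improving the previous bound of $\tilde O(n^{7/4})$.

## 1. Introduction

Consider a network with $n$ nodes, $m$ edges and diameter $D$. In the KT$_1$ CONGEST model, messages have $O(\log n)$ bits and each node initially knows its neighbors' identifiers. The notation $\tilde O$ hides factors polylogarithmic in $n$.

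Gallager, Humblet and Spira [GHS] compute the MST asynchronously with $O(m+n\log n)$ messages. King, Kutten and Thorup [KKT] showed that $\tilde O(n)$ messages suffice in synchronous KT$_1$ networks, and left the asynchronous case open.

Mashreghi and King gave the first asynchronous algorithm with $o(m)$ messages on dense graphs [MK18]. They later improved its running time and obtained a time–message trade-off [MK19]. Dufoulon, Kutten, Moses, Pandurangan and Peleg [DKMPP] used that trade-off to obtain sublinear time. To our knowledge, it has remained open whether any asynchronous algorithm beats the exponent $3/2$.

| Source | Model | Messages | Time |
|---|---|---|---|
| [KKT] | synchronous | $\tilde O(n)$ | $\tilde O(n)$ |
| [GK], [GP] | synchronous | $\tilde O(n^{3/2})$ | $\tilde O(D+\sqrt n)$ |
| [IKM] | synchronous | $\tilde O(n^{4/3})$ | $\tilde O(n^{1/6}D+\sqrt n)$ |
| [MK18] | asynchronous | $O(n^{3/2}\log^{3/2}n)$ | $\tilde O(n^{3/2})$ |
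| [MK19] | asynchronous | $O(n^{3/2}\log^2 n)$ | $O(n)$ |
| [MK19] with [DKMPP] | asynchronous | $\tilde O(n^{7/4})$ | $\tilde O(D^{1+\varepsilon}+\sqrt n)$ |
| **Theorem 1** | asynchronous | $\tilde O(n)$ | $\tilde O(n)$ |
| **Theorem 2** | asynchronous | $\tilde O(n^{3/2})$ | $\tilde O(D+\sqrt n)$ |

Ghaffari and Trygub [GT] later removed the factor $D^\varepsilon$ from the underlying $\tilde O(m)$-message algorithm of [DKMPP].

**Theorem 1.** In the asynchronous KT$_1$ CONGEST model there is a private-coin algorithm that, with high probability, elects a leader, computes the MST and detects termination, using $O(n\log^8 n)$ messages and $\tilde O(n)$ time.

The same bounds follow for broadcast and for counting the nodes. Broadcast alone needs $n-1$ messages, so the exponent is optimal. We have not optimized the logarithmic factors.

**Theorem 2.** If the nodes know $n$ within a constant factor, the MST can be computed asynchronously, with high probability, in $\tilde O(D+\sqrt n)$ time with $\tilde O(n^{3/2})$ messages.

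This running time is optimal up to polylogarithmic factors, even in synchronous networks [DHK+].

### The idea

A tree on a node set $K$ can find an outgoing edge with $\tilde O(|K|)$ messages using linear sketches [AGM, KKM, KKT]. The difficulty under asynchrony is deciding when to search again. If the scheduler releases neighbors one at a time, a large tree may repeat its search $\Omega(n)$ times.

Our starting point is the key idea of Izumi, Kitamura and Masuzawa [IKM]. They cluster a sampled subgraph and then *close* the clusters, using sketches to expose the outgoing edges that the sample missed. They use closedness to bound the stretch of a synchronous spanner, and they can afford to leave some clusters open.

We use closedness for synchronization: a closed part knows exactly which neighbors it must wait for. For this we must close every surviving part, at polylogarithmic cost per node. Three ingredients make that possible.

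1. We close the components of each sample only with respect to the next denser sample in a nested sequence. This resembles the sampling recursion of Karger, Klein and Tarjan [KKTa].
2. A part does not recover its whole boundary itself. It repeatedly exposes a spanning forest of the graph in which its exterior is contracted to one vertex. Using the strong components of Benczúr and Karger [BK], we show that the parts together expose all their boundaries in $O(\log^2 n)$ rounds (Lemma 6). Repeated forest removal goes back to sparse connectivity certificates [NI].
3. Every partition and every exposed edge is determined by the random bits, independently of the schedule. This lets us apply the sample-and-wait technique of [MK18] against an adaptive scheduler.

Section 3 defines and analyzes an ideal process with no timing. Sections 4 and 5 implement it asynchronously. Section 6 proves Theorem 2.

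## 2. Model and tools

The network $G=(V,E)$ is connected and is fixed before any random bits are drawn. Identifiers are distinct. Identifiers and weights are positive integers, and the nodes know an upper bound $N=n^{O(1)}$ on them and on $n$. Each edge has a *name* in $[1,N^2]$, computed from its endpoints' identifiers. Names break ties between weights. A *word* is $O(\log n)$ bits.

Messages have arbitrary finite delays, chosen by an adversary who sees all states and all past random bits. As in [MK18, MK19], every node starts on its own, without having to receive a message. We allow the adversary to choose the finite starting times.

Time is measured from the last start. For this purpose, a link carries one message at a time in each direction and delivers it within one unit. We may assume that links are FIFO, by using acknowledgments. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$.

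For an edge set $W$, let $\partial_W(A)$ be the set of edges of $W$ with exactly one endpoint in $A$. A *barrier* on a rooted tree is a broadcast followed by a convergecast, in which each node reports only after finishing its current task.

Fix a power of two $k=\Theta(\log N)$, with $k\ge16$ and a sufficiently large leading constant. All failure probabilities below are $N^{O(1)}e^{-\Omega(k)}$.

Let $M$ be the least power of two with $M\ge\max(8N^2,k)$. A *hash function* is a uniformly random affine map on the field with $M$ elements, viewed as a map from names to $\{0,\dots,M-1\}$. Its values are uniform and pairwise independent, and it is described by $O(1)$ words.

**Counting sketches.** We use the following form of the Alon–Matias–Szegedy theorem [AMS]. There is a random linear map, described by $O(k)$ words and having $O(k)$ rows with entries $\pm1$, with this property: for every fixed $x\in\{-1,0,1\}^{N^2}$, the image of $x$ yields a number $\sigma$ such that

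$$\|x\|_2^2/2\le\sigma\le\|x\|_2^2$$

with probability $1-e^{-\Omega(k)}$.

**Lemma 3 (isolation).** Let $S$ be a nonempty set of names, and let $B\subseteq S$ satisfy $|B|\ge|S|/2$. Let $p$ be a power of $1/2$ with $1/8\le p|S|\le1/2$. For a hash function $g$, with probability at least $1/32$ exactly one $e\in S$ has $g(e)<pM$, and this $e$ lies in $B$. In particular, the element of $S$ minimizing $g$ lies in $B$ with probability at least $1/32$.

*Proof.* By pairwise independence, each $e\in B$ is the unique such element with probability at least $p(1-p|S|)\ge p/2$. These events are disjoint, and $|B|p/2\ge1/32$. ∎

**Lemma 4 (strong components; cf. [BK]).** The vertices of any multigraph can be partitioned into *classes* such that:

- (a) each class is a singleton or induces a $k$-edge-connected subgraph;
- (b) among any $t$ classes, at most $kt$ edges join different classes.

*Proof.* Start from the whole vertex set. While some current set induces a subgraph with a cut of fewer than $k$ edges, split it along that cut. The final sets satisfy (a).

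Given $t\ge1$ classes, exactly $t-1$ splits have some of these classes on both sides. Every edge between two of the classes belongs to one of those cuts. This proves (b). ∎

To *thin* an edge set, draw independent hash functions $g_1,\dots,g_{k/2}$ and keep the edges $e$ with $g_j(e)\equiv0\pmod k$ for some $j$. Each edge is kept with probability at most $1/2$.

**Lemma 5.** A $k$-edge-connected multigraph on at most $n$ vertices remains connected after thinning with probability at least $1-n(3/4)^{k/2}$.

*Proof.* Let $c_j$ be the number of components formed by the edges that $g_1,\dots,g_j$ keep. Condition on these functions and suppose $c_j\ge2$.

For each component, fix $k$ edges leaving it. By inclusion–exclusion, $g_{j+1}$ keeps one of them with probability at least $1-\binom k2/k^2\ge1/2$. The number of components drops by at least half the number of components that acquire an outgoing edge. Hence the expected drop is at least $c_j/4$.

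It follows that $\mathbb E[c_{j+1}-1]\le\frac34\,\mathbb E[c_j-1]$. Markov's inequality finishes the proof. ∎

## 3. The ideal process

In this section $G$ may be any connected multigraph with at most $n$ vertices and distinct edge names. We call the random choices of this section the *main randomness*.

The two endpoints of an edge need common hash functions to agree on whether it is sampled. Since coins are private, we maintain a partition of $V$ into *fragments*, each with its own seed. A fragment $X$ runs the procedure Explore$(X)$, which either establishes that $X=V$ or finds an edge leaving $X$.

### 3.1 Explore$(X)$

The *seed* of $X$ consists of $O(k^2)$ words describing $k$ independent thinnings. They define

$$E=E_0\supseteq E_1\supseteq\dots\supseteq E_k.$$

We have $E_k=\emptyset$ except with probability at most $N^2 2^{-k}$.

Within Explore$(X)$, every vertex is either *live* or *escaped*. The live vertices are partitioned into *parts*. Initially each vertex of $X$ is a part by itself, and all other vertices are escaped.

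Every escaped vertex of $X$ holds a *witness*, which is an edge of $\partial_E(X)$. Suppose that an edge $e$ joins a part $K$ to an escaped vertex $v$. When $K$ *escapes through* $e$, all its vertices become escaped. Their witness is $e$ if $v\notin X$, and is the witness of $v$ otherwise.

For each *scale* $i=k-1,\dots,0$, set $H=E_i$ and $Z=\emptyset$, and perform the following. We call $Z$ the set of *exposed* edges.

**Closing rounds.** Repeat $R=8k^2$ times. All parts $K$ act simultaneously, using the state at the start of the round.

1. *Expose.* In $(V,H\setminus Z)$, contract $V\setminus K$ to one vertex if it is nonempty, and delete loops. Let $F_K$ be the minimum spanning forest of this multigraph, with edges ordered by name.
2. *Probe.* Draw a fresh hash function $g$. If $\partial_{H\setminus Z}(K)$ is nonempty, take its least edge in the order $(g(e),\mathrm{name}(e))$. If this edge leads to an escaped vertex, $K$ escapes through it at the end of the round.

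At the end of the round, add all the forests $F_K$ to $Z$.

**Merge.** Unite parts that are connected through edges of $Z$ with two live endpoints. Then each resulting part that has a $Z$-edge to an escaped vertex escapes through the least-named such edge.

This completes the description of Explore. Note that $|F_K|\le|K|$ and that every edge of $F_K$ has an endpoint in $K$. In particular, $|Z|\le R|X|$.

Following [IKM], call a part $K$ *closed* if $\partial_H(K)\subseteq Z$. Let $I_i$ be the following statement:

> The parts are exactly those connected components of $(V,E_i)$ that are contained in $X$.

**Lemma 6 (closing).** Fix the seed and a partition of $(V,E_i)$ into classes as in Lemma 4. Suppose that each class is connected in $(V,E_{i+1})$, and that $I_{i+1}$ holds at the start of scale $i$. Then, except with probability at most $N^2e^{-k}$, every part remaining after the closing rounds is closed.

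*Proof.* By the hypotheses, each class initially lies in one part or is entirely escaped. This remains true, because parts escape as a whole.

Call an edge of $H\setminus Z$ *pending* if it joins different classes and has a live endpoint. An edge that is not pending never becomes pending. Every edge of $\partial_{H\setminus Z}(K)$, for a part $K$, is pending. So it suffices to show that no pending edges remain.

Condition on the state at the start of a round. Let $a$ be the number of pending edges with two live endpoints, and let $b$ be the number with exactly one. Put $\Phi=a+b$. We claim that $\Phi$ drops by at least $\Phi/(8k)$ in expectation.

*Case 1: $a\ge\Phi/4$.* Let $t$ be the number of live classes incident with a pending edge. Lemma 4(b) gives $a\le kt$.

Consider one of these classes $C$, contained in a part $K$. The cut around $C$ is nonempty in the contracted multigraph defining $F_K$. Therefore $F_K$ contains an edge leaving $C$, and this edge is pending. One edge serves at most two classes. Thus at least $t/2\ge a/(2k)\ge\Phi/(8k)$ pending edges are exposed.

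*Case 2: $a<\Phi/4$.* For a part $K$, let $a_K$ and $b_K$ count the edges of $\partial_{H\setminus Z}(K)$ that lead to live and to escaped vertices, respectively. Then $\sum_K a_K\le2a$ and $\sum_K b_K=b$. Consequently

$$\sum_{K:\ b_K\ge a_K}b_K\ \ge\ b-2a\ =\ \Phi-3a\ >\ \Phi/4.$$

By Lemma 3, a part with $b_K\ge a_K$ and $b_K>0$ escapes with probability at least $1/32$. When it does, its $b_K$ edges to escaped vertices stop being pending. These edge sets are disjoint for different parts. So the expected drop is at least $\Phi/128\ge\Phi/(8k)$.

This proves the claim. After $R=8k^2$ rounds we have $\mathbb E[\Phi]\le N^2e^{-k}$, and Markov's inequality applies. ∎

**Lemma 7.** For every fixed nonempty $X\subseteq V$, the following hold w.h.p. At every Merge, all parts are closed. If $X=V$, Explore$(X)$ ends with the single part $V$. Otherwise it ends with every vertex of $X$ holding a witness.

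*Proof.* Choose the classes of $(V,E_i)$ by a fixed rule. They are independent of the thinning that produces $E_{i+1}$. By Lemma 5, w.h.p. every class at every scale $i$ is connected in $(V,E_{i+1})$. Also $E_k=\emptyset$ w.h.p., which gives $I_k$.

Assume $I_{i+1}$ at the start of scale $i$. By Lemma 6, w.h.p. all parts are closed at the Merge. We show that $I_i$ holds afterwards.

A part that survives the Merge is connected in $H=E_i$. No edge of $H$ leaves it, since such an edge would lie in $Z$ and would have caused a further union or an escape. So the part is a component of $(V,E_i)$ contained in $X$.

Conversely, by induction on the escapes, every escaped vertex has an $E_i$-path to $V\setminus X$. Hence a component contained in $X$ has only live vertices, and is therefore a part. This proves $I_i$.

The lemma follows from $I_0$ and the connectivity of $G$. ∎

### 3.2 Growing the fragments

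Each fragment has a leader and a spanning tree. Initially the fragments are singletons. In each *phase*, every fragment $X$ does the following.

1. **Seed.** Draw a fresh seed and a fair coin.
2. Run Explore$(X)$. If it ends with the part $V$, stop.
3. **Join.** Let $e$ be the witness of the leader, and let $Y$ be the fragment at the other end of $e$. If $X$ has tails and $Y$ has heads, attach the tree of $X$ to that of $Y$ by $e$. The leader of $Y$ leads the union.

Condition on the earlier phases. The fragments are then fixed, so Lemma 7 applies to each. The coins are independent of the witnesses. Thus, when there are $c\ge2$ fragments, each joins another with probability $1/4$, and $c-1$ shrinks in expectation by a factor of at most $3/4$.

Hence, w.h.p., every call of Explore satisfies Lemma 7 and the process stops within $k+1$ phases. In that case we call the main randomness *good*.

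## 4. Searching while notifications are in transit

In the implementation, a part learns of edges exposed by other parts through messages that may be delayed arbitrarily. It must nevertheless compute exactly in $H\setminus Z$. The following primitive does this. It adapts the sample-and-wait technique of [MK18].

Let $A$ be a node set with a rooted spanning tree of depth at most $h$, where $h\ge1$. Let $W$ be an edge set such that each node of $A$ knows its incident $W$-edges. Let $Z$ be a **fixed** edge set. Over time, edges become *marked* at their endpoints, and marks are never removed. A node may also *query* the other endpoint of an edge about membership in $Z$.

We distinguish a safety hypothesis and a liveness hypothesis.

- **(S)** Only edges of $Z$ are ever marked. Edges of $Z$ with both ends in $A$ are marked at both ends before the call. Queries about boundary edges that were unmarked at the start of the call receive only truthful answers.
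- **(L)** Each edge of $\partial_Z(A)$ is eventually marked at its end in $A$, and each query is eventually answered.

The procedure **Test**$(A,W)$ decides whether $\partial_W(A)\subseteq Z$. It repeats the following iteration with fresh randomness, which we call *auxiliary*.

1. **Freeze.** During a barrier, each node records its list of unmarked incident $W$-edges. Let $S$ be the set of edges appearing on exactly one list. By (S), an internal edge appears on zero or two lists. So $S$ consists of the edges of $\partial_W(A)$ that were unmarked when the lists were recorded.

2. **Count.** Each node forms the incidence vector of its list, with entry $+1$ if it is the smaller endpoint and $-1$ otherwise. The sum of these vectors has squared norm $|S|$. The root broadcasts a counting sketch and collects the sum of the images. This gives an estimate $\sigma$, intended to satisfy $|S|/2\le\sigma\le|S|$. If $\sigma=0$, return *yes*.

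3. **Sample.** Choose a power $p$ of $1/2$ with $1/8<p\sigma\le1/4$. Repeat the following $k$ times.
   - Broadcast a hash function $g$, and collect the XOR of the names of all list entries with $g(e)<pM$.
   - Check by broadcast and convergecast whether the result appears on exactly one list.
   - If it does, query that edge. If the edge is not in $Z$, return *no*.

4. **Wait.** The root broadcasts
$$(\pi,\tau)=\begin{cases}(1,\ \lceil\sigma/2\rceil)&\text{if }\sigma\le8k,\\ (4k/\sigma,\ k)&\text{otherwise.}\end{cases}$$
For each listed edge that has become marked, or becomes marked later, its endpoint flips a fresh coin and creates a token with probability $\pi$. Each node passes to its parent the first $\tau$ tokens that it creates or receives. When the root has $\tau$ tokens, it starts the next iteration. Tokens from old iterations are discarded.

Call an iteration *faulty* if one of the following occurs:

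- the estimate $\sigma$ is outside $[|S|/2,|S|]$;
- $S\ne\emptyset$ and $|S\setminus Z|\ge|S|/2$, but Step 3 ends without returning *no*;
- the first $\lceil\sigma/2\rceil$ coins are flipped and create fewer than $\tau$ tokens;
- $\tau$ tokens are created within the first $\lfloor\sigma/8\rfloor$ flips.

**Lemma 8.** Assume (S). Conditioned on any preceding history, an iteration is faulty with probability $e^{-\Omega(k)}$. If no iteration is faulty, then:

- (a) Test makes $O(\log n)$ iterations and sends $O(|A|\log^2n)$ messages.
- (b) Any answer it returns is correct. If the answer is *yes*, every edge of $\partial_W(A)$ is marked at its end in $A$.
- (c) Under (L), Test returns. Once all marks have arrived and queries are answered on receipt, it returns within $\tilde O(h)$ message delays.

*Proof.* The sets $S$ and $Z$ are fixed before the sketch and the hash functions are drawn. So the first kind of fault has probability $e^{-\Omega(k)}$. Given a correct estimate, $1/8\le p|S|\le1/2$. Lemma 3 then bounds the probability of the second kind by $(31/32)^k$.

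Whatever the schedule, the coins are independent with bias $\pi$ when listed in the order in which they are flipped. If $\pi=1$, the last two kinds of fault are impossible. Otherwise the two token counts have means at least $2k$ and at most $k/2$, respectively. Chernoff bounds give fault probabilities at most $e^{-k/4}$ and $e^{-k/6}$.

Now suppose there are no faults. When Step 4 ends, more than $\sigma/8\ge|S|/16$ edges of $S$ have been marked. So the next set $S$ is smaller by a factor of at most $15/16$. Since $\tau\le4k$, each iteration uses $O(k|A|)$ messages. This proves (a).

The answer *yes* is given only when $S=\emptyset$. The answer *no* is given only on finding an edge of $S\setminus Z$. This proves (b).

If Step 4 is reached, then $|S\cap Z|>|S|/2\ge\sigma/2$. Under (L), at least $\lceil\sigma/2\rceil$ coins are eventually flipped, so at least $\tau$ tokens are created. The cap on forwarding still lets $\tau$ tokens reach the root. Apart from waiting for marks and answers, an iteration consists of $O(k)$ tree traversals and queries. This proves (c). ∎

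**Least edges.** Suppose edges have distinct $O(\log n)$-bit keys that contain their names and are known to their endpoints in $A$. Apply Test to the edges of $W$ with key at most a threshold, and binary search on the threshold. This finds the least edge of $\partial_{W\setminus Z}(A)$, or reports that there is none, with $O(|A|\log^3n)$ messages. The result does not depend on the schedule.

**Lemma 9.** Let $K$ have a rooted spanning tree, and suppose (S) and (L) hold for every $A\subseteq K$. Consider $(V,W\setminus Z)$ with $V\setminus K$ contracted. In the absence of faults, $K$ can compute its minimum spanning forest under the key order with $O(|K|\log^4n)$ messages. On completion, both endpoints of every forest edge have been told that it was selected.

*Proof.* We run Borůvka's algorithm with the contracted vertex passive. Initially each vertex of $K$ is an active *group*. Each iteration has two stages, and each stage ends with a barrier on the tree of $K$.

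In the first stage, each active group uses its own tree to select its least outgoing edge in $W\setminus Z$, if it has one. It announces the selection to the other endpoint and waits for an acknowledgment.

In the second stage, consider each edge selected by two groups of $K$. Its larger endpoint performs a broadcast and convergecast along the edges selected so far in this computation. The nodes it reaches form a new active group. All other nodes of $K$ are inactive from then on.

Since keys are distinct, every cycle of selections consists of two groups choosing the same edge. So a group becomes inactive only if it has no outgoing edge, or if selected edges connect it to the contracted vertex. Each new active group contains at least two old ones. Hence none remain after $\lfloor\log_2N\rfloor+1$ iterations.

At that point the selected edges span every component. By the cut property, they form the minimum spanning forest. The groups within an iteration are disjoint, so each iteration costs $O(|K|\log^3n)$ messages. ∎

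## 5. Asynchronous implementation

### 5.1 Conventions

A *step* is one Seed, one closing round, one Merge or one Join. All fragments use the same numbering of steps. With good main randomness there are $O(k^2R)=O(\log^4n)$ steps.

Each node performs the steps in order, at its own pace, and keeps its history. A node that has escaped in its own fragment's Explore completes the remaining steps of that call immediately. Messages are tagged with their step, fragment, part and subroutine counters, which takes $O(\log n)$ bits.

Whatever step it has reached, a node always acknowledges announcements, forwards floods and handles queries. A query sent in step $s$ concerns only the recipient's history through step $s-1$. It is answered as soon as the recipient has completed step $s-1$. Any other message that arrives early is buffered.

For the main randomness, each node has a separate block of private random bits for every step. A fragment's seed and coin come from its leader. A part's probe function comes from its least-identifier member. The ideal process is thus a function of the input and these blocks. Auxiliary randomness is drawn separately.

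Every part has a rooted spanning tree, and its members know all their incident edges in that tree. For a fragment tree we require less: a node learns each incident tree edge eventually, but need not know when it has learned them all. We therefore use fragment trees only for *floods*. A node forwards a phase-$\ell$ flood over every other incident tree edge created before phase $\ell$, including edges that it learns of later.

### 5.2 The steps

**Seed.** The leader floods its identifier, seed and coin. On receiving them, a node can compute its incident edges in each $E_i$.

**Closing round $j$.** Each part computes $F_K$ by Lemma 9, with $W=H$. It finds its probe edge by a least-edge search. It then queries the other endpoint for its fragment, status and witness, treating a node of another fragment as escaped. The part broadcasts the outcome and ends the round with a barrier.

The announcements of forest edges serve as the marks. In round $j$, a node regards an edge as marked if it has sent or received an announcement on it for its own fragment, the current phase and scale, and a round before $j$. A queried node says that an edge is in $Z$ exactly when it has itself sent such an announcement for the querying fragment.

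**Merge.** Each part $K$ runs Test$(K,H)$, now using the marks of all $R$ rounds. Since $K$ is closed, the answer is *yes*. By Lemma 8(b), each node of $K$ then knows **all** its incident edges in $Z$. It queries their other endpoints for fragment, status and witness.

The live nodes now know their exact neighborhoods in the graph of live–live $Z$-edges. They compute the unions by $\lceil\log_2N\rceil$ ordinary Borůvka iterations, with the parts as initial groups. In each iteration:

1. Each node sends its group identifier to all its neighbors in this graph and waits for theirs.
2. Each group uses its tree to select its least-named edge to another group.
3. Each node tells every such neighbor whether their edge was selected, and waits for the same information.
4. The larger endpoint of each doubly selected edge becomes the root of the merged tree and broadcasts its identifier. A group with no outgoing edge stays unchanged.

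Finally, each resulting part finds by convergecast its least-named $Z$-edge to an escaped vertex, if there is one, and broadcasts the outcome.

**Join.** The leader floods its witness. The endpoint of the witness inside the fragment queries the other endpoint for its coin. If the coins call for a join, it announces the new tree edge and waits for an acknowledgment. It then floods the outcome through the old fragment. The old leader starts the next Seed exactly when its fragment did not join another.

### 5.3 Proof of Theorem 1

Fix good main randomness. We may even reveal it to the adversary. All fragments, parts and sets $Z$ of the ideal process are now fixed, as Lemma 8 requires.

**Safety.** We claim that, up to the first fault, every selected forest edge and every step outcome agrees with the ideal process. We use induction on the events of the execution. Given correct answers from Test, each step follows its definition in Section 3. So it suffices to check (S) for a call on a set $A$ inside a part $K$.

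- By induction, every mark is on an edge exposed in an earlier round, and hence on an edge of $Z$.
- An edge of $Z$ with both ends in $K$ can only have been exposed by $K$. It was marked at both ends before the barrier that ended that round.
- Consider an edge of $Z$ that is unmarked at its endpoint in $A$ when the call starts. That endpoint did not announce it, so the other endpoint does. The other endpoint answers only after completing the previous step, by which time it has sent the announcement. Conversely, it answers positively only for edges of $Z$.

Thus (S) holds.

**Messages.** Up to the first fault, Lemmas 8 and 9 show that a closing round costs $O(|K|\log^4n)$ messages for each part $K$. The parts of all fragments are disjoint, so this is $O(n\log^4n)$ in total.

In a fragment $X$, a Merge costs
$$O\big(|X|\log^2n+(|X|+|Z|)\log n\big)=O(|X|\log^3n)$$
messages. Seed and Join cost $O(|X|\log^2n)$. Summing over the $O(\log^4n)$ steps gives $O(n\log^8n)$.

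In particular, only $\tilde O(n)$ iterations of Test begin before the first fault. By Lemma 8 and a union bound, w.h.p. there is no fault. Assume this from now on.

**Liveness.** Suppose that every node eventually completes step $s-1$. Then every query of step $s$ is eventually answered. All announcements of earlier steps are eventually delivered, so (L) holds and every Test in step $s$ returns.

All fragment-tree edges from earlier phases also become known, so every flood reaches its whole fragment. In a Merge, the neighbor exchanges take place on an edge set known to both endpoints, so its Borůvka iterations finish one after another. All remaining operations are broadcasts and convergecasts on fully known trees. Thus every node completes step $s$.

**Time.** Let $h\ge1$ bound the diameter of every tree used. In a given step and Borůvka iteration, an edge is incident with at most two fragments, two parts and two groups. Each of these sends polylogarithmically many messages over it. So every edge carries $\tilde O(1)$ messages in the entire execution, and each message is delivered in $\tilde O(1)$ time, including queueing.

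Once all nodes have completed step $s-1$, all marks needed in step $s$ have arrived, and its queries are answered on receipt. By Lemma 8(c), step $s$ then finishes within $\tilde O(h)$ time. The total time is $\tilde O(h)$, which is $\tilde O(n)$.

**Output.** By Lemma 7, a part survives scale $0$ only if it equals $V$. Its root therefore knows that it has a spanning tree of the network, and becomes the leader.

The leader applies Lemma 9 with $K=V$, $W=E$ and $Z=\emptyset$, ordering edges by weight and then by name. W.h.p. this computes the MST with $O(n\log^4n)$ further messages and $\tilde O(n)$ time. A final broadcast announces termination. ∎

## 6. Near-optimal time

The proof above gives time $\tilde O(h)$ whenever all trees have diameter at most $h$. To obtain $h=O(\sqrt n)$, we run the algorithm on star clusters. The surrounding reduction follows [GK, MK19]. Our algorithm replaces the spanning-forest stage of [MK19], which takes linear time at this message budget.

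We use one further published result.

> **Ghaffari–Trygub [GT].** In an asynchronous CONGEST network with $n$ nodes, $m'$ edges and diameter $D'$, the MST can be computed deterministically in $\tilde O(D'+\sqrt n)$ time with $\tilde O(m')$ messages.

Thresholds involving $n$ below use the nodes' common estimate of $n$.

### Stage 1: clusters

Each node becomes a *center* with probability $1/\sqrt n$. Put $\Delta=\lceil k\sqrt n\rceil$.

A non-center of degree at least $\Delta$ queries its $\Delta$ least-identifier neighbors and joins the least center among them. W.h.p. such a center exists for every such node. Each center asks all its neighbors whether they joined it, and each neighbor answers once it has decided. The center thereby learns its whole *cluster*, which is a star.

All remaining nodes are *unclustered* and have degree less than $\Delta$. Each announces this on all its edges. Let $Z^0$ be the set of edges incident with unclustered nodes.

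W.h.p. there are $O(\sqrt n)$ centers. This stage therefore takes $O(1)$ time and $\tilde O(n^{3/2})$ messages. Its outcome does not depend on the schedule, and we condition on it.

### Stage 2: shallow spanning trees

Let $G'$ be the subgraph induced by the clustered nodes. In each component of $G'$, run the process of Section 3 on the multigraph obtained by contracting the clusters and deleting loops. The implementation of Section 5 needs two changes.

First, a singleton fragment, part or group is now a whole cluster, with its star as its tree and its center as its root. Edges inside a cluster cancel in every Test and are never selected.

Second, every Test uses $Z\cup Z^0$ in place of $Z$. The announcements of unclustered nodes count as marks in every step, and these nodes answer every membership query positively. Edges of $Z^0$ are otherwise ignored. No edge of $Z^0$ has two clustered endpoints, so (S) and (L) still hold.

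Every tree now consists of whole stars, joined by edges that form a tree on those stars. A tree containing $s$ clusters has diameter less than $3s$. Hence $h=O(\sqrt n)$.

By Section 5.3, omitting the final MST computation, each component of $G'$ obtains a rooted spanning tree $B$ in $\tilde O(\sqrt n)$ time. The total number of messages is $\tilde O(n)$, and the diameters of these trees sum to $O(\sqrt n)$.

The last Merge runs Test with $H=E_0$, which includes all incident edges. By Lemma 8(b), every clustered node then knows exactly which of its edges lie in $Z^0$.

### Stage 3: the minimum spanning forest of $G'$

Each component now computes its own MST, using barriers on $B$ between operations. This is standard (see [GK, MK19]), and we include a short argument sufficient for our bounds.

Maintain a partition into subtrees of the MST, called *pieces*. Each node knows its piece's label and size and its own incident edges in the piece. In an *aggregation*, each piece sums one word per member and returns the sum to all its members.

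Pieces with at most $\sqrt n$ nodes aggregate on their own trees. The $O(\sqrt n)$ larger pieces share $B$. Each node sends its parent the partial sums for its subtree in increasing label order, followed by an end marker. The root then streams the totals down. By pipelining, one aggregation for all pieces takes $O(\sqrt n)$ time and $O(\sqrt n)$ messages per node on average.

The root of $B$ supplies counting sketches. Binary search then finds the lightest outgoing edge of every piece with $O(\log^2n)$ aggregations, w.h.p. Each piece flips a coin, and a tails piece joins along its selected edge if the other piece has heads. The joining pieces report their sizes over these edges. The heads pieces total them and return the new size and label. Distributing the coins, sizes and labels takes $O(1)$ aggregations on the old pieces.

As in Section 3.2, $k$ repetitions suffice w.h.p. Over all components, this stage takes $\tilde O(\sqrt n)$ time and $\tilde O(n^{3/2})$ messages.

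### Stage 4: the MST of $G$

Let $Q$ be the union of $Z^0$, the trees $B$ and the minimum spanning forest of $G'$. Every node knows its incident edges in $Q$, and $|Q|=\tilde O(n^{3/2})$. Every edge outside $Q$ is the heaviest edge on some cycle of $G'$. So $Q$ contains the MST of $G$.

The graph $(V,Q)$ has diameter $D+O(\sqrt n)$. To see this, follow a shortest path of $G$. On first reaching a component of $G'$, travel along its tree $B$ to the last vertex of the path in that component, and continue from there. Each tree is used at most once, and all other edges used lie in $Z^0$.

Finally, run the Ghaffari–Trygub algorithm on $(V,Q)$. A node buffers that algorithm's messages until it has finished Stage 3. This is indistinguishable from message delay, and it adds $\tilde O(\sqrt n)$ time. The total is $\tilde O(D+\sqrt n)$ time and $\tilde O(n^{3/2})$ messages, which proves Theorem 2. ∎

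## 7. Scope

Both algorithms are Monte Carlo, like those of [KKT, MK18, MK19]. They hash identifiers, which is necessary because of the $\Omega(m)$ lower bound for comparison-based algorithms [AGPV]. They also share with [MK18, MK19] the assumption that every node starts on its own. We make no claim about the adversarial wake-up model [RT], in which a node may sleep until it receives a message.
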